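# Calabi–Yau moduli spaces of Kummer surfaces

Claude

*Autonomous unpublished manuscript*

> We determine the primes $p$ for which the moduli space of Kummer surfaces of $(1,p)$-polarised abelian surfaces is birationally equivalent to a Calabi–Yau threefold. There are thirteen of them, from $167$ to $337$. We also show that for $p=269$ the Kodaira dimension is $1$.

Nieto's quintic parametrises Kummer surfaces of type $(1,3)$ with a level structure, and it has a Calabi–Yau model ([BN], [HNS]). Gritsenko asked which Siegel modular threefolds have such a model: see [FS], where more examples with level structure are given. We answer this question for the moduli spaces $\mathcal K_p$ of Kummer surfaces of type $(1,p)$, with $p$ prime and no level structure. Our main result, Theorem 4.1, is that $\mathcal K_p$ has a Calabi–Yau model if and only if
$$p=167,\ 173,\ 197,\ 223,\ 233,\ 239,\ 251,\ 271,\ 277,\ 281,\ 313,\ 331,\ 337.\tag{$*$}$$

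These moduli spaces were introduced in [GH1], and some of small level are shown to be uniruled in [GH2] and [Ba]. The first canonical forms on them were constructed as Borcherds products in [GPY] and [GW], and Ibukiyama [Ib] gave a formula for $p_g(\mathcal K_p)$. What is still needed is an upper bound for all the plurigenera. We get it by showing that Humbert surfaces force so much vanishing on a pluricanonical form that only one leading Fourier–Jacobi coefficient is possible.

Our use of modular curves through a cusp is modelled on Hirzebruch's work on Hilbert modular surfaces [Hi] and on the restriction method of Poor and Yuen [PY]. Theta blocks and the order function of a Jacobi form are due to Gritsenko, Skoruppa and Zagier [GSZ]. For related estimates by means of Taylor coefficients, see [LW].

2020 Mathematics Subject Classification 14K10; 14J32, 11F46, 11F50

## 1. Background and notation

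By a Calabi–Yau threefold we mean a projective threefold $Y$ with at worst $\mathbb Q$-factorial terminal singularities, $K_Y\sim0$ and $h^1(\mathcal O_Y)=h^2(\mathcal O_Y)=0$. We write $\mathbf e(x)=e^{2\pi ix}$, and $\varphi$ is Euler's function.

Let $p$ be an odd prime and let $T=\mathbb Z^3$ carry the form
$$Q(b,j,c)=bc-pj^2,\qquad \langle y,y\rangle=2Q(y).$$
Put $f=(0,0,1)$, and let $C\subset T_{\mathbb R}$ be the cone $Q>0$, $b>0$. Let $L=U\oplus T$, where $U$ is a hyperbolic plane. The domain $\mathcal H=T_{\mathbb R}+iC$, with coordinates $Z=(\tau_1,\tau_2,\tau_3)$, is a Siegel upper half-space. The map $Z\mapsto(1,-Q(Z),Z)$ identifies it with the period domain of $L$. By [GH1], Proposition 1.2 and Theorem 1.5,
$$\mathcal K_p=\mathcal H/\Gamma,\qquad \Gamma=\mathrm O^+(L).$$
Birational invariants always refer to a smooth projective model.

**Theorem 1.1.** ([Ib]) *We have $p_g(\mathcal K_p)=1$ precisely for the primes $(*)$, and $p_g(\mathcal K_{269})=2$.*

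These values are listed in §8 of [Ib]. For the absence of further primes below $1000$ we rely on that computation; the spaces of forms are also tabulated in [ALRTV]. For $p>1000$, bound the Bernoulli number in Ibukiyama's formula by its Euler product, and the class numbers by $L(1,\chi)\le\frac12\log D+\frac34$ ([Lo]). The least favourable case is $p\equiv1\bmod 24$, and one obtains
$$2p_g>\tfrac1{2880}p^2-\tfrac7{576}p^{3/2}+\tfrac1{10}p-\tfrac14\sqrt p\log p>2.$$

From now on $m>0$ is even and $F\,dZ^{\otimes m}$ is a nonzero regular $m$-canonical form on a smooth projective model of $\mathcal K_p$. Thus $F$ is a modular form of weight $3m$ for $\Gamma$. A *root* is a vector $r\in L$ with $\langle r,r\rangle=-2$. The reflection in $r$ belongs to $\Gamma$, so the quotient map is ramified along $r^\perp$, and $F$ vanishes there to order at least $m$.

The *exponents* of $F$ are the $\nu\in T^\vee\cap\overline C$ for which $\mathbf e(\langle\nu,Z\rangle)$ occurs in its Fourier series. For nonzero $y\in T\cap\overline C$, let $v(y)$ be the least value of $\langle\nu,y\rangle$ on the exponents. For a root $r\in T$ we put $v(r)=m$. We call $z\in T$ *positive for $y$* if $Q(z)\ge-1$ and $\langle y,z\rangle>0$.

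**Lemma 1.2.** *Let $0\ne y\in T\cap\overline C$. Then $v(y)\ge m$. If $\nu$ is an exponent with $\langle\nu,y\rangle=v(y)$ and $z$ is positive for $y$, then $\langle\nu,z\rangle\ge v(z)$.*

*Proof:* We may take $y$ primitive. Extend it to a basis of $T$, and let $q_1,q_2,q_3$ be the corresponding coordinates on $T_{\mathbb C}/T$. The map to the smooth model extends meromorphically across an open part of $q_1=0$, so the pullback of our form is regular there. Since $dZ$ has a simple pole along $q_1=0$, we get $v(y)\ge m$.

The second claim needs proof only when $z$ is a root. Then $F$ vanishes to order at least $m$ along $\langle z,Z\rangle\in\mathbb Z$. So the finite part of its Fourier series supported on $\nu+\mathbb Zz$ is divisible by $(1-\mathbf e(\langle z,Z\rangle))^m$. Its extreme exponents are therefore $\nu$ and $\nu+nz$, with $n\ge m$. The reflection $\nu\mapsto\nu+\langle\nu,z\rangle z$ exchanges them, so $\langle\nu,z\rangle=n$. ∎

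We put
$$M=v(f),\qquad\delta=M-m\ge0.$$

## 2. Humbert surfaces

A *plane* is a primitive sublattice $\mathfrak b\subset T$ of rank $2$ that meets $C$. Write $\mathfrak b=s^\perp$ with $s\in T^\vee$ primitive. The *height* of $z\in T$ over $\mathfrak b$ is $|\langle s,z\rangle|$, which equals $|\det(y,y',z)|$ for any basis $y,y'$ of $\mathfrak b$.

The locus $\langle s,Z\rangle=0$ covers a Humbert surface. Let $k=k(\mathfrak b)$ be the order of $F$ along it, and let $g$ be the restriction of $F/\langle s,Z\rangle^k$. Then $g$ is modular of weight $3m+k$ for the stabiliser of $s$. It vanishes to order at least $m$ along $r^\perp$ for every root $r\perp s$.

Define $v_g$ from the exponents of $g$ as we defined $v$. These exponents are restrictions of exponents of $F$, so $v_g\ge v$. Lemma 1.2 holds for $g$ and vectors of $\mathfrak b$, with the same proof of the second claim. It holds equally for the leading Taylor coefficient of $F$ along $\langle s,Z\rangle=\beta$, for any real $\beta$.

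**Lemma 2.1.** *Let $y\in T\cap C$ and $z+z'=ty$, with $z,z'$ positive for $y$. If $\mathfrak b_i$ are distinct planes containing $y$, and $z$ has height $h_i$ over $\mathfrak b_i$, then*
$$t\,v(y)\ge v(z)+v(z')+\sum h_i\,k(\mathfrak b_i).$$
*If $y,z$ is a basis of a plane $\mathfrak b$, and $g$ has order $e$ along $\mathbb Cy$, then*
$$t\,v_g(y)\ge v_g(z)+v_g(z')+e.$$

*Proof:* The terms of $F$ with $\langle\nu,y\rangle=v(y)$ form a Laurent polynomial. It is divisible by $\prod(1-\mathbf e(\langle s_i,Z\rangle))^{k(\mathfrak b_i)}$, so it has exponents $\nu,\nu'$ with $\langle\nu'-\nu,z\rangle\ge\sum h_ik(\mathfrak b_i)$. Now write
$$t\,v(y)=\langle\nu,z\rangle+\langle\nu'-\nu,z\rangle+\langle\nu',z'\rangle$$
and apply Lemma 1.2. The argument for $g$ is the same. ∎

Call a primitive vector $y\in T\cap C$ *special* if $n=Q(y)$ is $3,4,5,8,9$ or $11$. Put $\gamma(y)=12/[\mathrm{SL}(2,\mathbb Z):\Gamma_0(n)]$, which is $3,2,2,1,1,1$ respectively.

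**Lemma 2.2.** *If $y\in\mathfrak b$ is special and $g$ has order $e$ along $\mathbb Cy$, then $k+e\ge\gamma(y)v_g(y)-m$.*

*Proof:* Identify $(x_1,x_2,\alpha y)\in U\oplus\mathbb Zy$ with the matrix $\begin{pmatrix}n\alpha&x_2\\ nx_1&-n\alpha\end{pmatrix}$. Conjugation by $\Gamma_0(n)$ preserves this lattice and is trivial on its discriminant group. It therefore extends to $L$ by the identity on the orthogonal complement. The roots of $U\oplus\mathbb Zy$ are the traceless elements of the Fricke coset, and their reflections induce the Fricke involution.

So the leading Taylor coefficient $G(\tau)$ of $g$ along the curve $Z=\tau y$ is a nonzero modular form of weight $2(3m+k+e)$ for $\Gamma_0(n)$, and a Fricke eigenform. It has order at least $v_g(y)$ at the cusps $\infty$ and $0$. It has order at least $m$ at the Fricke fixed points in the upper half-plane, since these are orthogonal to roots.

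It also has order at least $m$ at every other cusp. Indeed, $\det L$ is squarefree, so $\Gamma$ is transitive on isotropic lines of $L$, and we can move such a cusp to the standard one. The generator of its stabiliser becomes translation by some $y^*\in T\cap C$, and the order of $G$ is at least $v(y^*)\ge m$.

Count the fixed points and the other cusps together, giving weight $\frac13$ to the elliptic point when $n=3$. The total is $\frac43,2,2,4,4,4$ respectively, that is, $4/\gamma(y)$. The valence formula gives
$$2(3m+k+e)/\gamma(y)\ge2v_g(y)+4m/\gamma(y).\qquad∎$$

**Proposition 2.3.** *(i) Let $y,z$ be a basis of $\mathfrak b$ with $y$ special. If $z+z'=\gamma y$, where $\gamma\le\gamma(y)$ and $z,z'$ are positive for $y$, then*
$$k(\mathfrak b)\ge v(z)+v(z')-m+(\gamma(y)-\gamma)v(y).$$

*(ii) Let $y,y'$ be a basis of $\mathfrak b$ with both vectors special. Suppose that $z+y'=(\gamma(y)+1)y$ and $y+z'=(\gamma(y')+1)y'$, with $z$ positive for $y$ and $z'$ positive for $y'$. Then*
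$$2k(\mathfrak b)\ge v(z)+v(z')-2m.$$

*Proof:* For (i), eliminate $e$ between Lemmas 2.1 and 2.2. In (ii) the same elimination gives $k+v_g(y)\ge v(z)+v_g(y')-m$. Add the corresponding inequality at $y'$. ∎

**Corollary 2.4.** *(i) Let $y,z$ be a basis of $\mathfrak b$, with $y$ special and $z\in C$. Suppose that $\gamma(y)y=z_0+z$ and $2z=z_1+z_2$, where $z_0$ is positive for $y$, and $z_1,z_2$ are positive for $z$ and have height $1$. Then $v(z)\ge v(z_1)+v(z_2)$ and $k(\mathfrak b)\ge2v(z_0)$.*

*(ii) In Proposition 2.3(ii), suppose that $z\in C$, that $z-f$ is a root which is positive for $z$, and that $f$ has height $1$. Then $v(z)\ge2M+m$.*

*Proof:* In (i), combine $k\ge v(z_0)+v(z)-m$ with $2v(z)\ge v(z_1)+v(z_2)+k$. In (ii), combine $2k\ge v(z)-m$ with $v(z)\ge M+m+k$. ∎

## 3. The boundary

Write $F=\sum_{i\ge M}\psi_i(\tau_1,\tau_2)\mathbf e(i\tau_3)$. The leading coefficient $\psi=\psi_M$ is a Jacobi form of weight $3m$ and index $Mp$. Its order function [GSZ] is
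$$o(x)=\min(n+lx+Mpx^2),$$
taken over the terms $\mathbf e(n\tau_1+l\tau_2)$ of $\psi$. It is even and has period $1$.

Let $E_b$ be the set of points of exact order $b$ in $(\mathbb Q/\mathbb Z)^2$. The order of $\psi$ along $\tau_2=\alpha\tau_1+\beta$ is the same for all $(\alpha,\beta)\in E_b$, and we call it $k_b$. For $j$ prime to $b$ it is at least the order of $F$ along $b\tau_2=j\tau_1$. These Humbert surfaces parametrise abelian surfaces containing an elliptic curve; $b=1,2$ give the product and bielliptic surfaces studied for type $(1,3)$ in [HNS].

We compare $\psi$ with a power of a theta block
$$\Theta=\eta(\tau_1)^{-15}\prod_{i=1}^{21}\vartheta(\tau_1,d_i\tau_2),\qquad\sum d_i^2=2p.$$
Here $\vartheta$ is the odd Jacobi theta function, and we always take $d_i\in\{1,\dots,10,12\}$. The block has weight $3$, index $p$ and trivial character. It vanishes only at torsion points, with order $\mu_b=\#\{i:b\mid d_i\}$ along $E_b$. Its order function is
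$$o_\Theta(x)=\tfrac14+\tfrac12\sum B(d_ix),\qquad B(x)=\{x\}^2-\{x\}+\tfrac16.$$

Fractions $j/b$ are always in lowest terms. Writing $[\,\cdot\,]$ for the least non-negative residue modulo $b$, put
$$\rho(j/b)=b^2o_\Theta(j/b)=2b^2-\tfrac12\sum[d_ij]\,(b-[d_ij]).$$
This is an integer congruent to $pj^2$ modulo $b$. We call $j/b$ *tight* if $\rho(j/b)\le b+1$.

The difference between $\psi$ and $\Theta^M$ is measured by
$$u=o-Mo_\Theta,\qquad a(j/b)=b\,u(j/b)+\delta,\qquad\varepsilon_b=k_b-M\mu_b.$$
The function $u$ is continuous and piecewise linear. If $\mu_b=0$ then $\varepsilon_b\ge0$.

**Lemma 3.1.** *(i) If $y=(b,j,c)$ with $b>0$ and $Q(y)\ge-1$, then*
$$a(j/b)\ge v(y)+\delta-M\,\frac{\rho(j/b)+Q(y)}b.$$
*In particular $a(x)\ge0$ if $x$ is tight.*

*(ii) If $b\in\{9,10,12\}$, $\mu_b\le1$ and $p$ is the square of a unit modulo $b$, then $\varepsilon_b\ge0$.*

*Proof:* The minimum of $\langle\nu,y\rangle$ over the exponents with $\langle\nu,f\rangle=M$ is $b\,o(j/b)+MQ(y)/b$. It is at least $v(y)$ by Lemma 1.2. For a tight fraction, choose $c$ so that $Q(y)=b-\rho$.

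In (ii) there is a root $r=(b,j,c)$. The vector $y=f+r$ has $Q(y)=b-1$, so it is special with $\gamma(y)=1$. Proposition 2.3(i) gives $k_b\ge M$. ∎

**Lemma 3.2.** *We have*
$$\varepsilon_b\ge3\delta+\frac{12}{|E_b|}\sum_{(\alpha,\beta)\in E_b}u(\alpha),\qquad\int_0^1u\le-\frac\delta4.$$

*Proof:* For $P=(\alpha,\beta)\in E_b$, let $G_P$ be the leading Taylor coefficient at $\tau_2=0$ of
$$\mathbf e\big(Mp(\alpha^2\tau_1+2\alpha\tau_2)\big)\,\psi(\tau_1,\tau_2+\alpha\tau_1+\beta).$$
The group $\mathrm{SL}(2,\mathbb Z)$, acting in weight $3m+k_b$, permutes the $G_P$ up to roots of unity. The valence formula for their product gives
$$\sum_P\operatorname{ord}_\infty G_P\le\tfrac1{12}|E_b|(3m+k_b),\tag1$$
and $\operatorname{ord}_\infty G_P\ge o(\alpha)$.

The sum of $B(\alpha)$ over all $n$-torsion points is $\frac16$ for every $n$. So the mean of $B(d\alpha)$ over $E_b$ is $\frac16$ if $b\mid d$ and $0$ otherwise. The mean of $o_\Theta(\alpha)$ is therefore $(3+\mu_b)/12$, and the first inequality follows. For the second, let $b$ run through large primes, for which $\varepsilon_b=0$. ∎

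For all our theta blocks $0$, $\frac13$ and $\frac12$ are tight. Discarding some of their contributions, we obtain from Lemma 3.2
$$\begin{aligned}
\varepsilon_4&\ge2a(\tfrac14)-2\delta,&\qquad 2\varepsilon_7&\ge a(\tfrac17)+a(\tfrac27)+a(\tfrac37),\\
\varepsilon_5&\ge a(\tfrac15)+a(\tfrac25)-\delta,& 2\varepsilon_8&\ge a(\tfrac14)+a(\tfrac18)+a(\tfrac38),\\
\varepsilon_6&\ge a(\tfrac16)-\delta,& 3\varepsilon_9&\ge\delta+2a(\tfrac13)+a(\tfrac19)+a(\tfrac29)+a(\tfrac49),\\
&&4\varepsilon_{12}&\ge2\delta+2a(\tfrac14)+a(\tfrac16)+a(\tfrac1{12})+a(\tfrac5{12}).
\end{aligned}\tag2$$

**Lemma 3.3.** *The slope of $u$ drops at $x=j/b$ by at least $b\sum_{i\ge1}\varphi(i)\varepsilon_{ib}$. Let $x'<x<x''$ be Farey neighbours of $x$, with denominators $b',b''$, and write $b'+b''=tb$. If $u$ is concave on $[x',x]$ and on $[x,x'']$, then*
$$t\,a(x)\ge a(x')+a(x'')+(t-2)\delta+\sum_{i\ge1}\varphi(i)\varepsilon_{ib}.\tag3$$

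*Proof:* The terms of $\psi$ that attain $o(x)$ give a Laurent polynomial in $\mathbf e(\tau_2)$. The drop in the slope of $o$ is the number of its nonzero roots, counted with multiplicity. It vanishes at $\mathbf e(\beta)$ to order at least $k_{ib}$ whenever $(x,\beta)\in E_{ib}$, and there are $b\varphi(i)$ such $\beta$. For $\Theta$ the same count is exact. This proves the first claim.

By concavity the drop is at most $bb'(u(x)-u(x'))+bb''(u(x)-u(x''))$, which gives (3). ∎

Whenever we use (3), all fractions interior to the two intervals have denominator at least $11$. The concavity is then automatic unless a denominator $12$ occurs, and in those cases we shall already know that $\varepsilon_{12}\ge0$.

Every fraction $j/b$ in $(0,\frac12)$ is the mediant of two Farey neighbours, its *parents*, whose denominators satisfy $b'+b''=b$. Let $X\subset[0,\frac12]$ be a finite set of fractions which contains those with $b\le7$ and the parents of each of its members with $b\ge8$. Put
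$$\sigma(X)=\sum_{j/b\in X,\ b\ge8}\frac1{b\,b'b''}.$$

**Proposition 3.4.** *Suppose that $\varepsilon_b\ge0$ for each fraction $j/b\in[0,\frac12]\setminus X$, and that one of the following holds:*

*(i) $\sigma(X)>\frac1{12}$, and $a\ge0$ on $X$;*

*(ii) $\sigma(X)>\frac1{12}+\frac1{45}$, $\frac1{10}\in X$, $a(1/b)\ge-\delta$ for $6\le b\le9$, and $a\ge0$ on the rest of $X$.*

*Then $M=m$ and $\psi$ is a constant multiple of $\Theta^m$.*

*Proof:* By Lemma 3.3, $u$ is concave between consecutive points of $X$. In case (i) it follows that $u\ge-\delta w$, where $w$ is the even periodic function that interpolates linearly the values $w(j/b)=1/b$ on $X$.

Interpolating at $0$ and $\frac12$ alone would give $\int_0^1w=\frac34$. Inserting a mediant lowers the value there from $2/b$ to $1/b$, and so lowers the integral by $1/(bb'b'')$. The fractions with $3\le b\le7$ contribute $\frac5{12}$ in all. Hence
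$$\int_0^1w=\tfrac13-\sigma(X)<\tfrac14.$$
In case (ii) we double $w(1/b)$ for $6\le b\le9$. This adds at most $\sum_{b=6}^92/(b^3-b)=\frac1{45}$, so the integral remains below $\frac14$.

Since $\int u\le-\delta/4$, we get $\delta=0$. Then $u\ge0$ and $\int u\le0$, so $u=0$. Lemma 3.2 now gives $\varepsilon_b\ge0$ for all $b$. Thus $\psi/\Theta^m$ is holomorphic and elliptic in $\tau_2$. It is therefore a modular form of weight $0$ in $\tau_1$, of order $0$ at infinity, and so is constant. ∎

## 4. Calabi–Yau models

**Theorem 4.1.** *Let $p$ be a prime. Then $\mathcal K_p$ is birationally equivalent to a Calabi–Yau threefold if and only if $p$ is one of the thirteen primes $(*)$. For these primes all plurigenera are $1$, and the leading Fourier–Jacobi coefficient of the canonical form is, up to a scalar, the theta block in Table 1.*

*Proof:* A Calabi–Yau threefold has $p_g=1$, so the condition is necessary by Theorem 1.1.

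For the converse we show that Proposition 3.4 applies to every nonzero $F$. Granting this, $F\mapsto\psi_m$ embeds the space of $m$-canonical forms in $\mathbb C\Theta^m$ for each even $m$. As $p_g=1$, all plurigenera equal $1$, and the case $m=2$ identifies the leading coefficient. By [Mo] and [Ka] there is a minimal model $Y$ with $K_Y$ torsion. Since $K_Y$ is also effective, $K_Y\sim0$. The fundamental group of a smooth model is a quotient of $\Gamma$, whose abelianisation is finite by Kazhdan's property (T). So $h^1(\mathcal O_Y)=0$, and $h^2(\mathcal O_Y)=0$ by Serre duality.

We take $\Theta$ and $X$ from Table 1, where exponents denote multiplicities. The set $X$ consists of the fractions with $b\le7$, the fractions $\frac18,\dots,\frac1n$, and the further fractions shown. The values of $\sigma$ are rounded down, and are to be compared with $\frac1{12}<0.0834$ and $\frac1{12}+\frac1{45}<0.1056$. The last column is found from the formula for $\rho$.

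**Table 1**

| $p$ | $d_i$ | $n$ | further fractions | $\sigma$ | not tight in $X$ |
|---|---|---|---|---|---|
| 167 | $1^4\,2^5\,3^3\,4^3\,5^2\,6^2\,7\,8$ | 10 | $\frac38,\frac29,\frac49,\frac3{10},\frac2{11},\frac3{11},\frac4{11},\frac5{12},\frac3{13},\frac4{13}$ | .0865 | none |
| 173 | $1^4\,2^4\,3^3\,4^4\,5^2\,6^2\,7\,8$ | 11 | $\frac38,\frac29,\frac49,\frac3{10},\frac2{11},\frac4{11}$ | .0853 | none |
| 197 | $1^4\,2^4\,3^3\,4^3\,5^2\,6^2\,7\,8^2$ | 11 | $\frac29,\frac49,\frac3{10},\frac2{11},\frac5{11},\frac5{12},\frac4{13},\frac3{14}$ | .0848 | $\frac18$ |
| 223 | $1^3\,2^4\,3^3\,4^3\,5^2\,6^3\,7\,8\,9$ | 12 | $\frac38,\frac29,\frac3{10},\frac2{11},\frac3{11}$ | .0844 | none |
| 233 | $1^4\,2^3\,3^2\,4^3\,5^2\,6^3\,7^2\,8^2$ | 13 | $\frac38,\frac29,\frac49,\frac3{10},\frac4{11},\frac5{11},\frac5{12},\frac4{13}$ | .1063 | $\frac18,\frac17,\frac16$ |
| 239 | $1^3\,2^4\,3^3\,4^3\,5^2\,6^2\,7^2\,8\;10$ | 12 | $\frac38,\frac29,\frac49,\frac3{10}$ | .0861 | $\frac27,\frac3{10},\frac37$ |
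| 251 | $1^3\,2^4\,3^3\,4^2\,5^3\,6^2\,7\,8^2\;10$ | 12 | $\frac38,\frac29,\frac49,\frac3{10}$ | .0861 | $\frac18,\frac38,\frac25$ |
| 271 | $1^3\,2^3\,3^3\,4^3\,5^2\,6^3\,7\,8\,9\;10$ | 13 | $\frac38,\frac49,\frac5{11}$ | .0872 | none |
| 277 | $1^3\,2^4\,3^3\,4^3\,5^2\,6^2\,7\,8\,9\;12$ | 12 | $\frac38,\frac29,\frac3{10},\frac2{11},\frac3{11},\frac4{11}$ | .0882 | $\frac1{12},\frac1{11}$ |
| 281 | $1^4\,2^3\,3^2\,4^3\,5^2\,6^2\,7\,8^2\,9\;10$ | 12 | $\frac38,\frac49,\frac3{10},\frac5{11}$ | .0856 | $\frac1{12},\frac1{11},\frac1{10},\frac19,\frac18$ |
| 313 | $1^3\,2^2\,3^3\,4^4\,5^2\,6^2\,7\,8^2\,9\;12$ | 12 | $\frac38,\frac29,\frac49,\frac3{10}$ | .0861 | $\frac29,\frac14$ |
| 331 | $1^3\,2^2\,3^3\,4^4\,5^2\,6^2\,7\,8\,9\;10\;12$ | 12 | $\frac38,\frac29,\frac49,\frac5{11}$ | .0863 | $\frac1{12},\frac29,\frac14$ |
| 337 | $1^3\,2^3\,3^2\,4^2\,5^2\,6^3\,7^2\,8^2\,9\;12$ | 14 | $\frac38,\frac29,\frac49,\frac3{10},\frac3{11},\frac5{11}$ | .1063 | $\frac19,\frac18,\frac17,\frac16,\frac37$ |

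In every row $\varepsilon_b\ge0$ for all $b\ge9$, either because $\mu_b=0$ or by Lemma 3.1(ii). The only exception is $\varepsilon_{12}$ for $p=331$. So it remains to deal with this number, with $\varepsilon_8$ for $p=197$, and with the last column. Nothing more is needed for $p=167,173,223,271$.

For the other primes we first apply Corollary 2.4, and convert the result by Lemma 3.1(i) or the definition of $\varepsilon_b$. Table 2 gives the data for part (i) of the corollary and Table 3 the data for part (ii). The positivity conditions, here and below, are checked by noting that $z+z'=ty$ implies $t\langle y,z\rangle=t^2Q(y)+Q(z)-Q(z')$.

**Table 2**

| $p$ | $y$ | $z_0$ | $z$ | $z_1$ | $z_2$ | conclusion |
|---|---|---|---|---|---|---|
| 197 | (8,3,222) | $f$ | (24,9,665) | (19,7,508) | (29,11,822) | $\varepsilon_8\ge0$ |
| 281 | (11,1,26) | (10,1,28) | (12,1,24) | $f$ | (24,2,47) | $a(\frac1{12})\ge0$, as $\rho=17$ |
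| 337 | (7,2,193) | $f$ | (21,6,578) | (24,7,688) | (18,5,468) | $\varepsilon_7\ge0$ |
| 337 | (11,2,123) | (6,1,56) | (16,3,190) | (5,1,68) | (27,5,312) | $a(\frac3{16})\ge-\delta$, as $\rho=25$ |

**Table 3.** In each row $z=(b,j,c)$ has $Q(z)=b-1$ and $\rho(j/b)=2b+1$.

| $p$ | $z$ | $y$ | $y'$ | $z'$ | conclusion |
|---|---|---|---|---|---|
| 239 | (10,3,216) | (13,4,295) | (16,5,374) | (19,6,453) | $a(\frac3{10})\ge0$ |
| 251 | (11,4,366) | (8,3,283) | (13,5,483) | (31,12,1166) | $a(\frac4{11})\ge0$ |
| 277 | (12,1,24) | (11,1,26) | (10,1,28) | (29,3,86) | $a(\frac1{12})\ge0$ |
| 313 | (9,2,140) | (14,3,202) | (19,4,264) | (24,5,326) | $a(\frac29)\ge0$ |
| 331 | (9,2,148) | (13,3,230) | (17,4,312) | (21,5,394) | $a(\frac29)\ge0$ |

We write $[x',x,x'']$ for inequality (3), and we drop terms already known to be non-negative.

**$p=197$.** We have $\varepsilon_8\ge0$, and $[\frac19,\frac18,\frac17]$ gives $a(\frac18)\ge0$.

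**$p=239$.** From $[\frac14,\frac27,\frac3{10}]$ and $[\frac25,\frac37,\frac49]$, both $a(\frac27)$ and $a(\frac37)$ are at least $\frac12\varepsilon_7$. Then (2) gives $\varepsilon_7\ge\frac12\varepsilon_7$, so all three numbers are non-negative.

**$p=251$.** From $[\frac38,\frac25,\frac37]$ and (2) we get $2a(\frac25)\ge a(\frac38)$. Then $[\frac4{11},\frac38,\frac25]$ gives $a(\frac38)\ge\frac23\varepsilon_8$, and $[\frac19,\frac18,\frac17]$ gives $a(\frac18)\ge\frac12\varepsilon_8$. By (2), $\varepsilon_8\ge\frac7{12}\varepsilon_8$. So all these numbers are non-negative.

**$p=277$.** Use $[\frac1{12},\frac1{11},\frac1{10}]$.

**$p=281$.** From $[\frac15,\frac29,\frac14]$ we get $a(\frac29)\ge\varepsilon_9-\delta$. So (2) gives $\varepsilon_9\ge\frac12a(\frac19)$, as well as $\varepsilon_8\ge\frac12a(\frac18)$. The inequalities $[\frac1{b+1},\frac1b,\frac1{b-1}]$ for $b=11,10,9,8$ give in turn
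$$a(\tfrac1{11})\ge\tfrac12a(\tfrac1{10}),\qquad a(\tfrac1{10})\ge\tfrac23a(\tfrac19),\qquad\tfrac56a(\tfrac19)\ge a(\tfrac18),\qquad a(\tfrac18)\ge\tfrac23a(\tfrac19).$$
The last two force $a(\frac19)\ge0$, and the other values follow.

**$p=313$.** From $[\frac29,\frac14,\frac27]$ and (2) we get $4a(\frac14)\ge2\delta+\varepsilon_4+\varepsilon_8\ge\frac52a(\frac14)$. So $a(\frac14)\ge0$.

**$p=331$.** Apply Proposition 2.3(i) to the relations
$$2(8,1,42)=f+(16,2,83),\qquad2(12,5,690)=(5,2,265)+(19,8,1115).$$
The first gives $\varepsilon_8\ge0$. The second gives $k(\mathfrak b)\ge m$ for a plane $\mathfrak b$ which contains $z=(17,7,955)$ and over which $f$ has height $1$. As $z-f$ is a root, Lemma 2.1 gives $v(z)\ge M+2m$. Since $\rho(\frac7{17})=35$, it follows that $a(\frac7{17})\ge-\delta$.

Now $[\frac7{17},\frac5{12},\frac37]$, $[0,\frac1{12},\frac1{11}]$ and $[\frac29,\frac14,\frac27]$, with the bound (2) for $\varepsilon_4$, give
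$$2a(\tfrac5{12})\ge\varepsilon_{12}-\delta,\qquad a(\tfrac1{12})\ge\varepsilon_{12}-\delta,\qquad a(\tfrac14)\ge\varepsilon_{12}.$$
By (2), $4\varepsilon_{12}\ge\frac12\delta+\frac72\varepsilon_{12}$. Hence $\varepsilon_{12}\ge\delta$, and $a(\frac1{12})$ and $a(\frac14)$ are non-negative.

In all the cases so far, Proposition 3.4(i) applies. For the last two primes we use Proposition 3.4(ii).

**$p=337$.** Since $\varepsilon_7\ge0$, $[\frac25,\frac37,\frac49]$ gives $a(\frac37)\ge0$. Apply (3) to the consecutive triples in the sequence $\frac1{10},\frac19,\frac18,\frac17,\frac16,\frac2{11},\frac3{16}$, using (2) for $\varepsilon_8$ and $\varepsilon_6$. This gives in turn $2a(\frac19)\ge a(\frac18)$ and
$$a(\tfrac18)\ge a(\tfrac17)\ge a(\tfrac16)\ge a(\tfrac2{11})\ge a(\tfrac3{16})\ge-\delta.$$

**$p=233$.** Put $y_0=(6,1,39)$, $y_1=(11,2,85)$ and $V=v(y_0)$. We use four planes through $y_0$. The relations
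$$2(7,1,34)=y_0+(8,1,29),\quad2(13,2,72)=y_0+(20,3,105),\quad2y_1=y_0+(16,3,131)$$
determine planes $\mathfrak b_1,\mathfrak b_2,\mathfrak b_3$. Proposition 2.3(i) gives
$$k(\mathfrak b_1)\ge V,\qquad k(\mathfrak b_2)\ge V,\qquad k(\mathfrak b_3)\ge V+v(y_1).$$
Lemma 2.1 for $3y_1=(5,1,47)+(28,5,208)$ gives $3v(y_1)\ge2m+k(\mathfrak b_3)$. Hence $k(\mathfrak b_3)\ge m+\frac32V$.

Let $\mathfrak b_4$ be spanned by $y_0$ and $f$. We claim that $k(\mathfrak b_4)\ge M+V$. Let $M'\ge M$ be the least index for which $\psi_{M'}$ has order exactly $k(\mathfrak b_4)$ along $E_6$, and form the $G_P$ of Lemma 3.2 from $\psi_{M'}$. Apply Lemma 1.2 to the leading Taylor coefficient of $F$ along $\tau_2=\alpha\tau_1+\beta$. This gives
$$b\operatorname{ord}_\infty G_P+M'Q(y)/b\ge v(y)$$
for $y=(b,j,c)$ with $b>0$, $j/b=\alpha$ and $Q(y)\ge-1$. Take $y=(1,0,-1)$, $(2,1,116)$, $(3,\pm1,78)$ and $(6,\pm1,39)$. These account for $2$, $4$, $6$ and $12$ points of $E_6$ respectively, so (1) becomes
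$$2(m+M')+4\big(\tfrac m2+\tfrac{M'}4\big)+6\big(\tfrac m3-\tfrac{M'}9\big)+12\big(\tfrac V6-\tfrac{M'}{36}\big)\le2\big(3m+k(\mathfrak b_4)\big).$$
This says that $k(\mathfrak b_4)\ge M'+V$, which proves the claim.

Finally, $10y_0$ is the sum of the roots $(32,5,182)$ and $(28,5,208)$. Their heights over $\mathfrak b_1,\dots,\mathfrak b_4$ are $3,1,1,2$. By Lemma 2.1,
$$10V\ge2m+3V+V+(m+\tfrac32V)+2(M+V),$$
so $5V\ge4M+6m$. As $\rho(\frac16)=11$, we obtain $a(\frac16)\ge-\frac15\delta$. Now $[\frac19,\frac18,\frac17]$ and $[\frac18,\frac17,\frac16]$, together with (2), give $a(\frac18)\ge\frac23a(\frac17)$ and $\frac56a(\frac17)\ge a(\frac16)$. All three values are therefore at least $-\delta$. ∎

The same inequalities can also detect positive Kodaira dimension.

**Theorem 4.2.** *The Kodaira dimension of $\mathcal K_{269}$ is $1$.*

*Proof:* It is at least $1$ because $p_g=2$. Take the block $1^3\,2^3\,3^2\,4^4\,5^3\,6^2\,7\,8\,9\;10$. Then $0,\frac19,\frac16,\frac14,\frac13,\frac25,\frac37,\frac12$ are tight, and $\varepsilon_{10}\ge0$ by Lemma 3.1(ii).

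Put $y_0=(3,1,90)$ and $V=v(y_0)$. Proposition 2.3(i) for $(16,5,421)=y_0+(13,4,331)$ gives a plane with $k\ge V$. Proposition 2.3(ii) for
$$z=y_0,\quad y=(14,5,481),\quad y'=(25,9,872),\quad z'=(36,13,1263)$$
gives another with $2k\ge V-m$. The vector $f$ has height $1$ over both. The involution $Z\mapsto\langle Z,y_0\rangle y_0-Z$ lies in $\Gamma$, so $v(3y_0-f)=M$. Lemma 2.1 gives $3V\ge2M+V+\frac12(V-m)$, whence $a(\frac13)\ge V-m\ge\frac43\delta$.

From $[\frac16,\frac15,\frac29]$ and (2) we get $2a(\frac15)\ge a(\frac29)$. Then $[\frac15,\frac29,\frac14]$ and $[\frac37,\frac49,\frac12]$ give
$$a(\tfrac29)\ge2\varepsilon_9-2\delta,\qquad a(\tfrac49)\ge a(\tfrac12)+\varepsilon_9-\delta.$$
Substituting in the bound (2) for $\varepsilon_9$ yields $0\ge\frac23\delta+a(\frac12)$. So $\delta=a(\frac12)=0$, and equality holds in $[\frac37,\frac49,\frac12]$. In particular $u$ is linear on $[\frac49,\frac12]$.

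Fix an irrational $x$ in this interval. The unique term $(n,l)$ of $\psi$ attaining $o(x)$ also attains $o(\frac12)$. It therefore lies on a line depending only on $m$, and in the region $l^2\le4mpn$. There are $O(m)$ such lattice points. Two forms with the same term have a linear combination in which it cancels, so the $m$th plurigenus is $O(m)$. ∎

*Remarks.* i) For the primes $(*)$ the canonical form is a Hecke eigenform of weight $3$. It is not a Gritsenko lift, because lifts have the opposite Atkin–Lehner sign ([Ib], §2).

ii) Borcherds product expressions for this form are given in [GPY] and [GW] for $p=167,173,197,223,251,271$. Our proof uses only its existence, and determines the leading coefficient for the other seven primes as well.

iii) We have not determined whether the minimal models in Theorem 4.1 are smooth.

## References

[ALRTV] E. Assaf, W. Ladd, G. Rama, G. Tornaría & J. Voight, *A database of paramodular forms from quinary orthogonal modular forms*, arXiv:2308.09824.

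[Ba] I. Barros, *A simple criterion for the uniruledness of an orthogonal modular variety*, arXiv:2503.16201.

[BN] W. Barth & I. Nieto, *Abelian surfaces of type $(1,3)$ and quartic surfaces with 16 skew lines*, J. Alg. Geom. **3** (1994), 173–222.

[FS] E. Freitag & R. Salvati Manni, *Some Siegel threefolds with a Calabi–Yau model*, arXiv:0905.4150.

[GH1] V. Gritsenko & K. Hulek, *Minimal Siegel modular threefolds*, Math. Proc. Cam. Phil. Soc. **123** (1998), 461–485.

[GH2] V. Gritsenko & K. Hulek, *Uniruledness of orthogonal modular varieties*, arXiv:1202.3361.

[GPY] V. Gritsenko, C. Poor & D.S. Yuen, *Antisymmetric paramodular forms of weights 2 and 3*, arXiv:1609.04146.

[GSZ] V. Gritsenko, N.-P. Skoruppa & D. Zagier, *Theta blocks*, arXiv:1907.00188.

[GW] V. Gritsenko & H. Wang, *Antisymmetric paramodular forms of weight 3*, arXiv:1906.09869.

[Hi] F. Hirzebruch, *Hilbert modular surfaces*, Enseign. Math. **19** (1973), 183–281.

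[HNS] K. Hulek, I. Nieto & G.K. Sankaran, *Heisenberg-invariant Kummer surfaces*, Proc. Edinburgh Math. Soc. **43** (2000), 425–439.

[Ib] T. Ibukiyama, *Dimensions of paramodular forms and compact twist modular forms with involutions*, arXiv:2208.13578.

[Ka] Y. Kawamata, *Abundance theorem for minimal threefolds*, Inv. Math. **108** (1992), 229–246.

[LW] J. Li & H. Wang, *On the vanishing order of Jacobi forms at infinity*, arXiv:2506.16083.

[Lo] S. Louboutin, *Majorations explicites de $|L(1,\chi)|$*, C. R. Acad. Sci. Paris **316** (1993), 11–14.

[Mo] S. Mori, *Flip theorem and the existence of minimal models for 3-folds*, J. Amer. Math. Soc. **1** (1988), 117–253.

[PY] C. Poor & D.S. Yuen, *Dimensions of cusp forms for $\Gamma_0(p)$ in degree two and small weights*, Abh. Math. Sem. Univ. Hamburg **77** (2007), 59–80.
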